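\documentclass[11pt,leqno]{amsart}
\usepackage{fullpage,amssymb,amsmath,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Af}{\mathbb A_f}
\newcommand{\HH}{\mathbb H}
\newcommand{\TT}{\mathbb T}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\bG}{\mathbf G}
\newcommand{\bI}{\mathbf I}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
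\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ht}{Ht}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title{Algebraic values of multiple elliptic gamma functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a number field with one complex place and $r\ge1$ real places. Following Bergeron, Charollois and Garc\'ia and Morain, one attaches to each ray class of $K$ a finite product of values of the multiple elliptic gamma function $G_r$. These numbers are expected to give units in the abelian extensions of $K$ and to obey a reciprocity law. We prove both statements, up to roots of unity, for all abelian extensions of exponent two and all $r$. The proof identifies the argument of the gamma product with the rotation angle of a closed geodesic in an arithmetic hyperbolic $3$-manifold, by comparing linking numbers through Jacquet's relative trace formula.
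\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Write $e(z)=e^{2\pi iz}$. For $\im\tau_i>0$, Nishizawa's \emph{multiple elliptic gamma function} \cite{Nishizawa} is
\[
G_r(z|\tau_0,\ldots,\tau_r)=\prod_{n_0,\ldots,n_r\ge0}\Big(1-e\big(-z+\textstyle\sum_i(n_i+1)\tau_i\big)\Big)\Big(1-e\big(z+\textstyle\sum_in_i\tau_i\big)\Big)^{(-1)^r}.
\]
The case $r=0$ is a theta function and the case $r=1$ is the elliptic gamma function. Their modular identities were extended to $r=1$ by Felder and Varchenko \cite{FV} and to all $r$ by Narukawa \cite{Narukawa}. Versions in which the product runs over the lattice points of a rational cone were developed by Felder, Henriques, Rossi and Zhu \cite{FHRZ}, by Winding \cite{Winding} and by Morain \cite{MorainI}. Winding also raised the question of what these functions have to do with topological invariants.

For $r=0$, modularity leads to complex multiplication: quotients of theta values at points of an imaginary quadratic field are units in its abelian extensions. Bergeron, Charollois and Garc\'ia \cite{BCG} conjectured that $G_1$ does the same for complex cubic fields, and Morain \cite{Morain,MorainIII} that $G_r$ does it for fields of degree $r+2$ with one complex place. This would describe Stark's units \cite{Stark} as complex numbers, and not only through their absolute values, as Hilbert's twelfth problem asks. Earlier conjectural formulas for their arguments are due to Charollois and Darmon \cite{CD} and to Ren and Sczech \cite{RS}. For $r=1$ the absolute value of the gamma product is computed in \cite{BCG}, and its independence of auxiliary choices is treated in \cite{Gray,Zhang}. For real quadratic fields, which also have unit rank one, Radchenko and Wheeler \cite{RW} proved that the analogous double sine values are algebraic. For $r\ge2$ the evidence for algebraicity has been, to our knowledge, numerical.

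In this paper we prove algebraicity for extensions of exponent two, for every $r$. Let $K\subset\CC$ have one complex place and $r\ge1$ real places. Fix an ideal $\ff\ne\cO_K$ and an ideal $\fa$ of prime norm $\ell$, prime to $\ff$. To a class $\fb$ in the narrow ray class group $\Cl^+(\ff)$ we attach in section \ref{sec:gamma} a number $\bG(\fb)$. It is a finite product of values of $G_r$ at points of $K$, read off from a triangulation of the unit torus. Let $H\subset\CC$ be a totally complex quadratic extension of $K$ whose character $\eta$ is defined modulo $\ff$. The units of $H$ of relative norm one form a group of rank one; let $u$ be an element of infinite order. By the class number formula, $L'(0,\eta)/\log|u|$ is rational. Our main result, theorem \ref{thm:main}, is the identity of \emph{complex} logarithms
\begin{equation}\label{eq:intro}
\sum_{\fb\in\Cl^+(\ff)}\eta(\fb)\log\bG(\fb)\equiv\frac{\eta(\fa)-\ell}{2}\prod_{\fp\mid\ff}\big(1-\eta(\fp)\big)\cdot\frac{L'(0,\eta)}{\log|u|}\,\log u\pmod{2\pi i\Q}.
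\end{equation}
It has the following consequence (corollary \ref{cor:two}). Let $H'/K$ be any extension of exponent two inside the narrow ray class field. For $g\in\mathrm{Gal}(H'/K)$ let $\bG(g)$ be the product of the $\bG(\fb)$ over the classes with Artin symbol $g$. Then there are an integer $m\ge1$ and a unit $\ve$ of $H'$ with
\[
\bG(g)^m=g(\ve)\qquad\text{for all }g.
\]
In particular every totally complex quadratic extension of $K$ is generated by a product of values of $G_r$.

The real part of \eqref{eq:intro} is a Kronecker limit formula combined with the class number formula. The difficulty lies in the imaginary part, about which the value $L'(0,\eta)$ says nothing. We obtain it from topology. The field $K$ and a quaternion algebra containing $H$ give a closed hyperbolic $3$-manifold, and $H$ gives closed geodesics in it whose complex length is a rational multiple of $\log u$. As in the formula of C\u alug\u areanu and White \cite{White}, the Gauss self-linking integral of such a geodesic equals minus its rotation angle, up to a rational multiple of $\pi$. On the other side we consider modular symbols in the locally symmetric space of $\PGL_2$ over $K$. Their linking integral fails to be rational because of the cusps, and we show that the defect is the argument of the gamma product. Both integrals are sums over double cosets, and the matching of orbital integrals discovered by Jacquet \cite{Jacquet} shows that they agree. So the functions of \cite{Winding} do compute invariants of manifolds, although of a different kind than the toric ones suggested there: they compute complex lengths of geodesics (corollary \ref{cor:length}).

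Several other ideas are borrowed. Yuan and Zhang \cite{YZ} extract an arithmetic invariant from the self-intersection term of a Gross--Zagier comparison. Darmon, Pozzi and Vonk \cite{DPV} use the modular symbol from $0$ to $\infty$ in their work on $p$-adic units. Our chains in torus bundles are a form of the Eisenstein cocycles of Sczech and Nori \cite{Sczech,Nori}, smoothed as in Cassou-Nogu\`es \cite{CN}. The cuspidal test function at an auxiliary prime is the usual device of the simple trace formula.

Section \ref{sec:gamma} defines the numbers $\bG(\fb)$. Section \ref{sec:integral} writes their logarithms as integrals over chains in a torus bundle. Section \ref{sec:linking} compares the two linking integrals, and section \ref{sec:main} deduces the main theorem.

{\bf Remark:} We do not determine the roots of unity, and we do not prove algebraicity for characters of order greater than two. For those, when $r\ge2$, even the existence of Stark's units is open in general. Also, Morain's numerical recipes choose auxiliary linear forms separately for the different simplices of the unit cycle. We choose them coherently, and show that all such choices give the same number up to a root of unity; we do not compare the two recipes.

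\section{Multiple elliptic gamma functions attached to a number field}\label{sec:gamma}

\subsection{Notation}
Throughout, $K\subset\CC$ has exactly one complex place, given by the inclusion, and $r\ge1$ real places. For $\alpha\in K$ let $\alpha'=(\alpha_1,\ldots,\alpha_r)$ be its real conjugates and $\sgn\alpha=\prod_j\sgn\alpha_j$. Let $K_+$ be the group of elements with all $\alpha_j>0$. Points of $K_\R=\CC\times\R^r$ are written $x=(w,x')$, so that
\[
\Tr(ax)=2\re(aw)+a'\cdot x'.
\]
The letter $U$ denotes a subgroup of finite index in $\cO_+^\times=\cO_K^\times\cap K_+$. By Dirichlet's theorem, $U$ acts freely and cocompactly on $E=\R_{>0}^r$ through its real conjugates. We orient $E$ by its coordinates $y_1,\ldots,y_r$.

\subsection{Cones from a triangulation}
Take a $U$-invariant triangulation of $E$, linear in the coordinates $\log y_j$. Give each vertex $v$ a label $a_v\in K_+$, with $a_{\ve v}=\ve^{-1}a_v$ for $\ve\in U$. For a simplex $\tau$ put
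\[
V_\tau=\{x\in K_\R:\Tr(a_vx)=0\text{ for all }v\in\tau\}.
\]
The letter $\sigma$ denotes a simplex of dimension $r$. If $a_0,\ldots,a_r$ are its labels, in an order giving the orientation of $E$, put
\[
D_i=(-1)^i\det(a_0',\ldots,a_{i-1}',a_{i+1}',\ldots,a_r'),\qquad\text{so that}\quad\sum_iD_ia_i'=0 .
\]
\begin{definition}
The labelled triangulation is \emph{generic} if, for each $\sigma$, the labels are linearly independent over $\Q$ and no $D_i$ is zero.
\end{definition}
Assume this. Then $V_\sigma=\R\gamma$ for some $\gamma\in K^\times$. The nonzero linear form $\sum_iD_i\Tr(a_ix)$ vanishes on $\gamma$ and on $\{w=0\}$. It is therefore a multiple of $\im(w/\gamma)$, and we choose the sign of $\gamma$ so that the multiple is positive. Put $s_i(x)=1$ if $\Tr(a_ix)>0$ and $s_i(x)=-1$ otherwise, and define the cones
\[
C_\sigma^\pm=\{x\in K_\R:\pm s_i(x)D_i>0\text{ for all }i\}.
\]
Since the labels lie in $K_+$, the $D_i$ do not all have the same sign. Hence on $C^\pm_\sigma$ some $s_i$ equals $1$, and
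\begin{equation}\label{eq:growth}
\pm\im(w/\gamma)\asymp\sum_i|\Tr(a_ix)|>0 .
\end{equation}
Let $Q_\sigma$ be the function equal to $(\mp1)^r\prod_i\sgn D_i$ on $C_\sigma^\pm$ and to zero elsewhere.

\subsection{The gamma products}
Let $\Lambda$ be a fractional ideal and $z\in K$. Take for $\gamma$ the generator of $\Lambda\cap V_\sigma$ with the above sign, and put
\[
G_\sigma(z+\Lambda)=\prod_\pm\ \prod_{\alpha\in((z+\Lambda)\cap C^\pm_\sigma)/\Z\gamma}\big(1-e(\pm\alpha/\gamma)\big)^{Q_\sigma(\alpha)}.
\]
By \eqref{eq:growth} this converges absolutely and is not zero. Apart from conventions on boundary faces, it is a value of the function attached in \cite{Winding,MorainI} to the simplicial cone $C^+_\sigma/\R\gamma$. To express it through $G_r$, choose $\omega_i\in\Lambda$ with $\Tr(a_k\omega_i)=0$ for $k\ne i$ and $D_i\Tr(a_i\omega_i)>0$. There is a finite set $\mathcal F\subset z+\Lambda$ such that the two index sets are $\mathcal F+\sum\Z_{\ge0}\omega_i$ and $\mathcal F+\sum\Z_{<0}\omega_i$, without repetition. Thus
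\[
G_\sigma(z+\Lambda)=\prod_{\alpha\in\mathcal F}G_r\Big(\frac\alpha\gamma\Big|\frac{\omega_0}\gamma,\ldots,\frac{\omega_r}\gamma\Big)^{\prod_i\sgn D_i}.
\]

Now let $\ff\neq\cO_K$ be a nonzero ideal and $U_\ff=\cO_+^\times\cap(1+\ff)$. Let $\fa$ and $\fb$ be integral ideals prime to $\ff$, with $N\fa=\ell$ prime, and put $\Lambda=\ff\fb^{-1}$. We call a generic triangulation \emph{adapted} if every line $V_\sigma$ contains an element of $\fa^{-1}\Lambda\setminus\Lambda$. Equivalently, $\fa^{-1}\Lambda=\Lambda+\Z\gamma/\ell$ for every $\sigma$.

\begin{definition}
For an adapted triangulation, invariant under some $U\subset U_\ff$, set
\[
\bG(\fb)=\Bigg(\prod_{\sigma\bmod U}\frac{G_\sigma(1+\Lambda)^\ell}{G_\sigma(1+\fa^{-1}\Lambda)}\Bigg)^{1/[U_\ff:U]},
\]
with any choice of the root.
\end{definition}
For $r=1$, $U=U_\ff$ and a single orbit of vertices, this includes the numbers $\mathbf\Gamma_{\fa,h}(\ff\fb^{-1})$ of \cite{BCG}.

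Adapted triangulations always exist. Take $U\equiv1\pmod\ell$ and a barycentric subdivision, so that the vertices of each $\sigma$ carry the $U$-invariant colours $0,\ldots,r$. Complete the linear form $\fa^{-1}\Lambda\to\fa^{-1}\Lambda/\Lambda\cong\mathbb F_\ell$ to a basis of $\mathrm{Hom}(\fa^{-1}\Lambda,\mathbb F_\ell)$ by forms $b_0,\ldots,b_r$. Label vertices of colour $i$ by elements of the trace dual of $\fa^{-1}\Lambda$ that reduce to $b_i$. A coset of a fractional ideal has dense image in $\R^r$, so we can also arrange that $a_v\in K_+$ and $D_i\ne0$.

\section{Integral representation}\label{sec:integral}

\subsection{Oscillating chains}
Chains are locally finite combinations of smooth simplices, taken up to subdivision, with rational coefficients of bounded denominator. The group $K\rtimes\cO_+^\times$ acts on $\cE=K_\R\times E$ by $(x,y)\mapsto(\ve x+b,\ve'y)$. A chain $C$ on $\cE$ is \emph{periodic} if it is invariant under some $\Lambda\rtimes U$. It is \emph{oscillating} if there are fractional ideals $\Lambda\subset\Lambda'$ such that $C$ is $\Lambda$-invariant and
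\[
\sum_{b\in\Lambda'/\Lambda}(C+b)=0 .
\]
Both properties are preserved by sums.

\begin{lemma}\label{lem:bound}
A periodic oscillating cycle bounds a periodic oscillating chain. If the cycle is invariant under a subgroup of $K\rtimes\cO^\times_+$ containing some $\Lambda\rtimes U$ with finite index, the chain can be chosen invariant too.
\end{lemma}
\begin{proof}
The covering $\cE/(\Lambda\rtimes U)\to\cE/(\Lambda'\rtimes U)$ is a map of torus bundles over $E/U$. It is an isomorphism on the rational homology of the fibres, hence of the total spaces. The cycle pushes forward to zero, so it bounds. Subtract from a bounding chain its average over $\Lambda'/\Lambda$. For the last statement, average over cosets.
\end{proof}

\begin{lemma}\label{lem:decay}
Let $C$ be an oscillating chain, restricted to a relatively compact subset of $E$. Let $\omega_T$, $T\ge1$, be smooth forms supported in $|x|\le cT$. Then $\int_C\omega_T=O(T^{-n})$ for every $n$ in each of the following cases.
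\begin{enumerate}
\item[(i)] Every derivative of the coefficients of $\omega_T$ of order $k$ in $w,\bar w$, and of any order in $x'$, is $O(T^{c-k})$.
\item[(ii)] For some $b\in K$ we have $\sum_{i=0}^{\ell-1}(C+ib)=0$, and the $k$-th derivatives of the coefficients in the direction $b$ are $O(T^{c-k})$.
\end{enumerate}
\end{lemma}
\begin{proof}
Decompose $C$ over $\CC$ into eigenvectors for translations. In case (ii) we may then assume $C+b=\chi C$ with $\chi\ne1$. Thus $(\chi-1)^k\int_C\omega_T$ is the integral over $C$ of the $k$-th difference of $\omega_T$ with step $b$. This is $O(T^{r+2+c-k})$.

In case (i) we may assume that $\Lambda'/\Lambda$ acts on $C$ by a character $\chi$, with $\chi(b)\ne1$ for some $b$. Choose a unit $\ve$ acting trivially on $\Lambda'/\Lambda$ with all $\ve_j\asymp T^{-2/(r+2)}$. Then $|\ve|\asymp T^{1-2/(r+2)}$. Argue as before with the step $\ve b$; each difference now gains a factor $T^{-2/(r+2)}$.
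\end{proof}

We apply the lemma to integrals over $C/U$ by restricting $C$ to a fundamental domain in $E$.

\subsection{A regularized integral}\label{sec:reg}
The functions
\[
|w|_y=|w|(y_1\cdots y_r)^{1/2},\qquad t=(x_1/y_1,\ldots,x_r/y_r)
\]
on $\cE$ are $U$-invariant, and so is the form $d\log w$. Let $\psi$ be a smooth compactly supported function on $[0,\infty)$, equal to $1$ near $0$, and put $\psi_T=\psi(|w|_y/T)$. Let $\theta$ be a compactly supported real $r$-form in the variable $t$, with $\int_{\R^r}\theta=(-1)^r$. We want to integrate
\[
\kappa_T=\psi_T\,d\log w\wedge\theta .
\]
On $\cE/U$ this form has compact support. It is smooth outside $\Sigma=\{w=0,\ |t|\le R\}$ for any large $R$. Let $\mathcal N=\{|w|_y<c\}$ be a tube on which $\psi_T=1$. Since $\cE/U$ is an oriented vector bundle of rank $r+2$ over an $r$-torus, we have two facts.
\begin{enumerate}
\item[(a)] $\mathrm H_{r+1}(\mathcal N,\mathcal N\setminus\Sigma;\Z)=0$. So an $(r+1)$-chain $C$ with coefficients in $m^{-1}\Z$, whose boundary misses $\Sigma$, can be moved off $\Sigma$ by adding the boundary of a compact chain in $\mathcal N$ with such coefficients.
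\item[(b)] $\mathrm H_{r+1}(\mathcal N\setminus\Sigma;\Z)$ is generated by a sphere in a fibre. So the closed form $d\log w\wedge\theta$ has periods in $2\pi i\Z$.
\end{enumerate}
We write $\int^*_C\kappa_T$ for the integral over the moved chain. By (b) it is well defined modulo $2\pi im^{-1}\Z$. For an $(r+2)$-chain $V$ with coefficients in $m^{-1}\Z$ we have
\begin{equation}\label{eq:stokes}
\int^*_{\partial V}\kappa_T\equiv\int_Vd\psi_T\wedge d\log w\wedge\theta\pmod{2\pi im^{-1}\Z}.
\end{equation}
Indeed, after moving $\partial V$ we split $V$ into a part missing $\Sigma$ and a compact part in $\mathcal N$. Stokes' theorem applies to the first part and (b) to the second.

Let $\cS$ be the space of locally constant, compactly supported, $\Q$-valued functions on the finite adeles $\Af$ of $K$. We restrict them to $K$ without comment. Let $\cS_0$ be the subspace where $\varphi(0)=0$ and $\int\varphi=0$. For a $U$-invariant $\varphi\in\cS_0$, the cycle
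\[
Z_\varphi=\sum_{\alpha\in K}\varphi(\alpha)\,\{\alpha\}\times E
\]
is periodic and oscillating, and misses $\{w=0\}$. Choose a $U$-invariant oscillating chain $W$ with $\partial W=Z_\varphi$, and put
\[
I_U(\varphi)=\lim_{T\to\infty}\int^*_{W/U}\kappa_T\ \in\ \CC/2\pi i\Q .
\]
The limit is taken in $\CC$, for a fixed moved chain $W'$, before reducing.

\begin{proposition}\label{prop:I}
The limit exists and does not depend on $W$, $\psi$ or $\theta$. The map $I_U$ is $\Q$-linear, $I_{U'}=[U:U']I_U$ for $U'\subset U$, and
\begin{equation}\label{eq:scale}
I_U(\varphi(\beta\,\cdot))=\sgn(\beta)\,I_U(\varphi)\qquad(\beta\in K^\times).
\end{equation}
\end{proposition}
\begin{proof}
Lemma \ref{lem:decay}(i) applies to $\partial_T\kappa_T$, which gives the limit. It also applies to the difference of the forms $\kappa_T$ for two choices of $\psi$. Two choices of $W$ differ by the boundary of an oscillating chain, so \eqref{eq:stokes} and the same lemma give independence of $W$.

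For an $(r-1)$-form $\Xi$ whose support is proper over $(w,y)$ and meets $\{w=0\}$ inside $\Sigma$, Stokes' theorem gives
\begin{equation}\label{eq:homotopy}
\int_{W'}\psi_T\,d\log w\wedge d\Xi=\int_{W/U}d\psi_T\wedge d\log w\wedge\Xi ,
\end{equation}
because $d\log w$ vanishes on $Z_\varphi$. Two choices of $\theta$ differ by $d\Xi$ with $\Xi$ a compactly supported form in $t$, and then the right side tends to zero by lemma \ref{lem:decay}(i).

Finally, the map $(x,y)\mapsto(\beta x,(|\beta_j|y_j)_j)$ preserves $d\log w$ and the orientation of $E$. It multiplies $|w|_y$ by a constant and $t_j$ by $\sgn\beta_j$. This gives \eqref{eq:scale}.
\end{proof}

\subsection{The real part}
Put $\zeta_U(\varphi,s)=\sum_{\alpha\in K_+/U}\varphi(\alpha)N\alpha^{-s}$. This is a finite combination of ray class $L$-functions, multiplied by exponentials $n^{\pm s}$. It is entire because $\int\varphi=0$. It vanishes at $s=0$ because $K$ has both a complex and a real place.

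\begin{proposition}\label{prop:klf}
For $\varphi\in\cS_0$ we have $\re I_U(\varphi)=-\frac12\zeta_U'(\varphi,0)$.
\end{proposition}
\begin{proof}
Let $\Psi(v)=-\int_v^\infty\psi(u)\,du/u$. Then
\[
\re\kappa_T=d\big(\Psi(|w|_y/T)\,\theta\big)-\tfrac12\sum_j\psi_T\,d\log y_j\wedge\theta .
\]
The last terms are smooth, and closed on $\mathcal N$. Their integrals over $W'$ and $W/U$ therefore agree, and tend to zero by lemma \ref{lem:decay}(i). Take $\theta$ supported where all $t_j>0$. By Stokes' theorem and the substitution $t_j=\alpha_j/y_j$, the first term contributes
\[
(-1)^r\int_{\R_{>0}^r}\ \sum_{\alpha\in K_+/U}\varphi(\alpha)\,\Psi\bigg(\frac{(N\alpha)^{1/2}}{T(t_1\cdots t_r)^{1/2}}\bigg)\,\theta .
\]
The Mellin transform of $\Psi$ decreases rapidly in vertical strips. Its only pole is at $s=0$, with leading term $-s^{-2}$. By Mellin inversion the inner sum tends to $-\frac12\zeta_U'(\varphi,0)$, uniformly on the support of $\theta$.
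\end{proof}

\subsection{Evaluation as a gamma product}

\begin{theorem}\label{thm:rep}
Let $\Lambda=\ff\fb^{-1}$ and $\varphi=\ell\,1_{1+\Lambda}-1_{1+\fa^{-1}\Lambda}$. For every adapted triangulation,
\[
\log\bG(\fb)\equiv I_{U_\ff}(\varphi)\pmod{2\pi i\Q}.
\]
In particular, up to roots of unity, $\bG(\fb)$ depends only on $\fa$ and the class of $\fb$ in $\Cl^+(\ff)$.
\end{theorem}
\begin{proof}
We choose $W$ to fit the triangulation, and then deform $\theta$ until it meets $W$ only along lines in the cones $C^\pm_\sigma$.

\emph{The chain.} We construct $W=\sum_\tau P_\tau\times\tau$, where $P_\tau$ is a chain in $K_\R$ of dimension $r+1-\dim\tau$. It will be supported in $1+\fa^{-1}\Lambda+V_\tau$ and oscillating for $\fa^{-1}\Lambda/\Lambda$. Let $P_\sigma$ be the sum of the lines $s\mapsto\alpha+s\gamma$, for $\alpha\in(1+\Lambda)/\Z\gamma$, each weighted by the periodic step function $p(s)$ of mean zero with
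\[
p'=\sum_{k\in\Z}\delta_{k/\ell}-\ell\sum_{k\in\Z}\delta_k .
\]
Then $\partial P_\sigma=\sum\varphi(\alpha)\{\alpha\}$. For smaller $\tau$ we use descending induction. The equation $\partial W=Z_\varphi$ asks that $\partial P_\tau$ be a signed sum of the $P_{\tau'}$, over the $\tau'$ having $\tau$ as a facet. This sum is an oscillating cycle, supported modulo $\Lambda$ on finitely many tori parallel to $V_\tau$. For $\sigma\supset\tau$, translation by $\gamma/\ell\in V_\tau$ acts trivially on the homology of these tori and generates $\fa^{-1}\Lambda/\Lambda$. So the cycle bounds, and as in lemma \ref{lem:bound} it bounds an oscillating chain. We make one choice for each $U$-orbit of simplices.

\emph{The form.} Let $(\lambda_v)$ be a smooth $U$-equivariant partition of unity on $E$, subordinate to the open stars of the vertices. Choose $c>0$ so that no $\Tr(a_v\alpha)$ with $\alpha\in1+\fa^{-1}\Lambda$ lies in $(0,c)$. Let $\mathrm{sg}$ be a smooth monotone function equal to $-1$ on $(-\infty,0]$ and to $1$ on $[c,\infty)$. For $0\le u\le1$ define $U$-invariant maps $\cE\to\R^r$ by
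\[
F=\Big(y_j\sum_v\lambda_v(y)\,\mathrm{sg}(\Tr(a_vx))\,a_{v,j}\Big)_{j},\qquad g_u=\frac{t}{\sqrt{1+u|w|_y^2+|t|^2}} .
\]
On $P_\tau\times\tau$ the factors $\mathrm{sg}$ that occur are the signs $s_v(x)$. Any $r$ of the vectors $a_v'$ of a simplex are independent. Hence $F$ can vanish on $W$ only for $y$ in the interior of some $\sigma$ and $x\in C^\pm_\sigma$. By compactness we can fix $\epsilon>0$ such that $|F|\ge2\epsilon$ on the part of $W$ over the $(r-1)$-skeleton, and on the lines of $P_\sigma\times\sigma$ outside $C^\pm_\sigma$.

Let $\theta_0$ be an $r$-form of integral $(-1)^r$, supported in the ball of radius $\epsilon/4$. We take
\[
\theta=(\epsilon g_0)^*\theta_0,\qquad\theta^\sharp=(F+\epsilon g_1)^*\theta_0 .
\]
The homotopies $\epsilon g_u$ and $uF+\epsilon g_1$ give $\theta^\sharp-\theta=d\Xi_1+d\Xi_2$. Since
\[
F\cdot t=\sum_v\lambda_v\,\mathrm{sg}(\Tr(a_vx))\big(\Tr(a_vx)-2\re(a_vw)\big)\ge-O(1+|w|_y),
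\]
both homotopies have norm at least $\epsilon/2$ once $|t|$ exceeds a fixed multiple of $1+|w|_y$. All our forms vanish there.

Now apply \eqref{eq:homotopy}. On the support of $d\psi_T$ we have $|w|_y\asymp T$. There each $w$-derivative of $g_u$ gains a factor $T^{-1}$, uniformly in $u$, so lemma \ref{lem:decay}(i) applies to the term with $\Xi_1$. Over a simplex $\tau\subset\sigma$, the map $F$ is constant in the direction $\gamma$, and each $x$-derivative of $g_1$ gains a factor $T^{-1}$. So lemma \ref{lem:decay}(ii), with $b=\gamma/\ell$, applies to the term with $\Xi_2$ on $P_\tau\times\tau$. We may therefore replace $\theta$ by $\theta^\sharp$ in the integral over $W'$.

By \eqref{eq:growth}, $W$ itself misses the set where $w=0$ and $|F+\epsilon g_1|\le\epsilon/4$. Off this set, $d\log w\wedge\theta^\sharp$ has periods in $2\pi i\Z$: it is the pullback of a form as in (b) under $(w,t,y)\mapsto(w,F+\epsilon g_1,y)$. So we may integrate over $W/U$ instead of $W'$, and we find
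\[
I_U(\varphi)\equiv\lim_{T\to\infty}\sum_{\sigma\bmod U}\int_{P_\sigma}k_T(x)\,d\log w,\qquad k_T(x)=\int_{\{x\}\times\sigma}\psi_T\,\theta^\sharp .
\]

\emph{The limit.} On $P_\sigma$, the function $k_T$ vanishes outside $C^\pm_\sigma$. For fixed $x\in C^\pm_\sigma$ and large $T$, it is $(-1)^r$ times the degree at $0$ of the map $\lambda\mapsto\sum\lambda_is_ia_i'$ on the standard simplex. That degree is the sign of $(\prod_is_i)\sum_is_iD_i$, which is $(\pm1)^r\prod_i\sgn D_i$. Hence $k_T(x)=Q_\sigma(x)$.

Consider a line $\alpha+s\gamma$ in $C^\pm_\sigma$ and put $z=\alpha/\gamma$. The $n$-th derivative in $s$ of $k_T/(s+z)$ is $O(|s+z|^{-n-1})$, uniformly in $T$ and in the line. Since $p$ has bounded iterated primitives, integration by parts bounds the contribution of the line by $O(|\im z|^{-n})$. By \eqref{eq:growth} we may pass to the limit line by line. Expanding $p$ in its Fourier series gives
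\[
\int_{-\infty}^\infty\frac{p(s)\,ds}{s+z}=\ell\log\big(1-e(\pm z)\big)-\log\big(1-e(\pm\ell z)\big)\qquad(\pm\im z>0).
\]
Summing over the lines with weights $Q_\sigma$ gives $\ell\log G_\sigma(1+\Lambda)-\log G_\sigma(1+\fa^{-1}\Lambda)$, as required. The last statement follows from \eqref{eq:scale}.
\end{proof}

Together with proposition \ref{prop:klf}, this gives
\begin{equation}\label{eq:klf}
\log|\bG(\fb)|^2=\zeta_\ff'(\fa\fb,0)-\ell\,\zeta_\ff'(\fb,0)
\end{equation}
for the partial zeta functions modulo $\ff$. For $r=1$ this is the limit formula of \cite{BCG}.

\subsection{Averaging against a character}
Let $\eta:\Af^\times/K_+\to\{\pm1\}$ be a continuous character, and give $\widehat{\cO}_K^\times$ volume one. For $\Phi\in\cS_0$, choose an open subgroup $\cK_A\subset\widehat{\cO}_K^\times\cap\ker\eta$ fixing $\Phi$. Put $U=K_+\cap\cK_A$ and
\[
\bI(\Phi)=\vol(\cK_A)\sum_{a\in\Af^\times/K_+\cK_A}\eta(a)\,I_U(\Phi(a^{-1}\cdot)),\qquad
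q(\Phi)=\left.\frac{1}{L(s,\eta)}\int_{\Af^\times}\Phi(a)\eta(a)|a|^s\,d^\times a\right|_{s=0}.
\]
By proposition \ref{prop:I}, $\bI(\Phi)$ does not depend on $\c K_A$. The number $q(\Phi)$ is rational, and is defined for all $\Phi\in\cS$.

\begin{lemma}\label{lem:unique}
If $\eta\ne\sgn$ on $K^\times$, then $\bI=0$. If $\eta=\sgn$ on $K^\times$, there is a constant $\bI_\eta\in\CC/2\pi i\Q$ such that
\[
\bI(\Phi)=q(\Phi)\,\bI_\eta\quad(\Phi\in\cS_0),\qquad\re\bI_\eta=-\tfrac12L'(0,\eta).
\]
\end{lemma}
\begin{proof}
For the first statement, replace $a$ by $\beta a$ with $\eta(\beta)\ne\sgn\beta$ and use \eqref{eq:scale}.

For the second, write $[b]\Phi=\Phi(b^{-1}\cdot)$. Both $\bI$ and $q$ transform by $\eta(b)$ under $[b]$. The quotient of $\cS$ by the relations $[b]\Phi=\eta(b)\Phi$ is spanned by $\prod_v\Phi^0_v$, where $\Phi^0_v=\eta_v1_{\cO_v^\times}$ if $\eta_v$ is ramified and $\Phi^0_v=1_{\cO_v}$ otherwise. One sees this at each place by averaging over $\cO_v^\times$. Choose $b$ with $\eta(b)=-1$. The operator $D=(1-[b])(|b|-[b])$ maps $\cS$ to $\cS_0$, so $\bI\circ D$ is a multiple of $q$. On $\cS_0$ we have $\bI\circ D=2(|b|+1)\bI$, which gives the constant. Its real part is read off from proposition \ref{prop:klf}.
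\end{proof}

The second case occurs exactly when $\eta$ belongs to a totally complex quadratic extension. It remains to find $\im\bI_\eta$.

\section{Linking numbers}\label{sec:linking}

Fix a totally complex quadratic extension $H/K$, with character $\eta$ and automorphism $z\mapsto\bar z$. Let $\nu$ be the number of finite primes of $K$ ramified in $H$. Choose $\rho\in K$ negative at every real place, and let
\[
B=H\oplus Hj,\qquad j^2=\rho,\quad jz=\bar zj .
\]
This quaternion algebra is ramified at all real places. Let $\TT=H^\times/K^\times$, a torus in $PB^\times$. Let $A\subset\PGL_2$ be the diagonal torus, identified with the multiplicative group by $a\mapsto\mathrm{diag}(a,1)$. At every place split in $H$, including the complex place, we identify $B_v$ with $M_2(K_v)$ so that $H_v$ is diagonal and $j=\left(\begin{smallmatrix}0&1\\\rho&0\end{smallmatrix}\right)$. At finite places, the maximal compact subgroups of $A_v$, $\TT_v$ and the group $\PGL_2(\cO_v)$ have volume one. We put
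\[
\delta(b,c)=\begin{pmatrix}1&b\\c&1\end{pmatrix}.
\]

\subsection{Test functions}
We define $\Q$-valued, locally constant, compactly supported functions $f=\prod f_v$ on $\PGL_2(\Af)$ and $f^B=\prod f_v^B$ on $PB^\times(\Af)$. Let $S$ be a nonempty finite set of finite places not split in $H$. We require it to contain the ramified ones and the nonsplit ones at which $\rho$ is not a unit.

For $v\in S$, let $f_v^B$ be the indicator function of $\{a(1+zj):a\in\TT_v,\ \rho z\bar z\in\fp_v\}$. Let $f_v$ vanish on matrices with a zero diagonal entry, and for $a\in A_v$ put
\[
f_v(\delta(b,c)a)=\tfrac12\Big(\eta_v(b)1_{\cO_v^\times}(b)1_{\fp_v}(c)+\eta_v(\rho c)1_{\cO_v^\times}(c)1_{\fp_v}(b)\Big)1_{\cO_v^\times}(a).
\]
At inert $v\notin S$, take the indicator functions of $\PGL_2(\cO_v)$ and of the image of $(\cO_{H_v}+\cO_{H_v}j)^\times$. At split $v$ take $f_v=f_v^B$, equal to the indicator function of $\PGL_2(\cO_v)$ except at two split primes $\fp_1,\fp_2$.

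At $\fp_1$ we take the idempotent $\mathsf c=\sum_\pi\dim(\pi)\,\mathrm{tr}\,\pi$, supported on $\PGL_2(\cO_{\fp_1})$, where $\pi$ runs over the cuspidal representations of $\PGL_2(\cO_K/\fp_1)$. It is rational valued, and its sum over any coset of a unipotent radical of this finite group is zero. At $\fp_2$ we take $\mathsf t*\mathsf t$. Here $\mathsf t$ is a nonzero integer polynomial in the usual Hecke operator, to be chosen in section \ref{sec:cycles}.

For $\xi=\rho z\bar z$ with $z\in H^\times$ put
\[
O(\xi)=\iint_{\TT(\Af)^2}f^B\big(a^{-1}(1+zj)a_1\big)\,da\,da_1,
\]
and put $O(\xi)=0$ for other $\xi\in K^\times$. By Hilbert's theorem 90, $\xi$ determines the double coset of $1+zj$ under $\TT(K)$. Further, set
\[
\mu=\int_{\TT(\Af)}f^B(a)\,da,\qquad\Phi_+(b)=\int_{A(\Af)}f(\delta(b,0)a)\,da,\qquad\Phi_-(c)=\int_{A(\Af)}f(\delta(0,c)a)\,da .
\]
Part (i) of the next lemma is an explicit case of Jacquet's matching \cite{Jacquet}.

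\begin{lemma}\label{lem:match}
{\rm(i)} If $b,c\in K$ and $\xi=bc$ is negative at every real place, then
\[
\iint_{A(\Af)^2}f\big(a^{-1}\delta(b,c)a_1\big)\,\eta(a)\,da\,da_1=\sgn(b)\,O(\xi).
\]
{\rm(ii)} We have $\Phi_\pm\in\cS_0$ and $q(\Phi_+)=(-1)^rq(\Phi_-)=2^{-\nu}\mu$.

\noindent{\rm(iii)} The number $\mu$ is rational and positive.
\end{lemma}
\begin{proof}
(i) We show that the local integral on the left is $\eta_v(b)O_v(\xi)$, where $O_v(\xi)=0$ if $\xi/\rho$ is not a local norm. The Hasse norm theorem then gives (i). At split places there is nothing to prove. Note that $a^{-1}\delta(b,c)a=\delta(b/a,ca)$. For $v\in S$ the integral is therefore
\[
\tfrac12\eta_v(b)\big(1+\eta_v(\rho\xi)\big)1_{\fp_v}(\xi),
\]
as required. At an inert $v\notin S$, we have $O_v(\xi)=1$ if $v(\xi)$ is even and $|1-\xi|=\max(1,|\xi|)$, and $O_v(\xi)=0$ otherwise. On the other side, $\int f_v(\delta(b,c)a_1)\,da_1$ is $1$ if $|1-\xi|=\max(1,|b|)\max(1,|c|)$, and $0$ otherwise. This condition says that $|1-\xi|=\max(1,|\xi|)$ and that $v(b)$ lies between $0$ and $v(\xi)$. The sum of $(-1)^k$ over the integers between $0$ and $v(\xi)$ is $1$ or $0$ according as $v(\xi)$ is even or odd.

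(ii) The factors at $S$ give $\Phi_\pm(0)=0$, and the factor at $\fp_1$ gives $\int\Phi_\pm=0$. At a split place the local factor of $q(\Phi_\pm)$ is $\Phi_{\pm,v}(0)$, which is the local factor of $\mu$. At nonsplit places the factor of $\mu$ is $1$. That of $q(\Phi_+)$ is $1$ outside $S$ and $1/(2L_v(0,\eta))$ in $S$, hence $1$ at inert and $1/2$ at ramified places. For $\Phi_-$ there is an extra factor $\prod_{v\in S}\eta_v(\rho)=\sgn\rho=(-1)^r$.

(iii) Only $\fp_1$ and $\fp_2$ matter. Cuspidal characters vanish on nontrivial diagonal elements, so the factor at $\fp_1$ is positive. For $\fp_2$, divide the Bruhat--Tits tree by the translation of length one along the apartment of $A$. Let $k$ be the indicator function of the image of this apartment, a single vertex. The factor is $\langle\mathsf t^2k,k\rangle=\|\mathsf tk\|^2$, and $\mathsf tk$ is nonzero at distance $\deg\mathsf t$ from that vertex.
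\end{proof}

\subsection{Cycles and bounding chains}\label{sec:cycles}
Let $\HH^3=\{(w,h):h>0\}$ be hyperbolic space, and $M_0=\{w=0\}$ the geodesic from $0$ to $\infty$. With coordinates $x_j+iy_j$ on $r$ upper half-planes, put
\[
X=\HH^3\times(\HH^2)^r=\R_{>0}\times\cE,\qquad M=\{x=0\}\subset X .
\]
Orient $M$ by $(h,y_1,\ldots,y_r)$. The group $\Gamma\subset\PGL_2(K)$ of elements with determinant in $K_+$ acts on $X$, and $\Gamma^B=PB^\times(K)$ acts on $\HH^3$. Choose product open compact subgroups $\cK\subset\PGL_2(\widehat\cO_K)$ and $\cK^B$ under which $f$ and $f^B$ are bi-invariant. We take them maximal at $\fp_2$, of principal level $\fp_1$ at $\fp_1$, and neat. We also require $\eta$ to be trivial on $\cK_A=\cK\cap A(\Af)$. Then
\[
Y=\Gamma\backslash\big(X\times\PGL_2(\Af)/\cK\big),\qquad Y^B=\Gamma^B\backslash\big(\HH^3\times PB^\times(\Af)/\cK^B\big)
\]
are manifolds with finite-dimensional homology, and $Y^B$ is a closed hyperbolic $3$-manifold. They do not depend on $\mathsf t$. \emph{We choose $\mathsf t$ to annihilate the rational homology and cohomology of both.}

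We view a chain $C$ on $Y$ as an invariant family of chains $C_g$ on $X$, and likewise on $Y^B$. The operators $\mathsf c$ and $\mathsf t$ act on chains and forms through the variable $g$, and are self-adjoint for the integration pairing. Define cycles by
\[
Z_g=\sum_{\delta\in\Gamma/K_+}\Big(\int_{A(\Af)}f(g^{-1}\delta a)\,da\Big)\,\delta M,\qquad
Z^B_g=\sum_{\delta\in\Gamma^B/\TT(K)}\Big(\int_{\TT(\Af)}f^B(g^{-1}\delta a)\,da\Big)\,\delta M_0 .
\]
By the finiteness of class numbers, $Z$ is a finite sum of modular symbols and $Z^B$ is a finite sum of closed geodesics.

For $g=\delta(b,0)ak$ with $k\in\PGL_2(\widehat\cO_K)$, define the height $\Ht=h^2y_1\cdots y_r|a|$. By reduction theory, for large $T$ the quotient of $\{\Ht>T\}$ by $K\rtimes K_+$ embeds in $Y$ with compact complement. Call a chain \emph{cylindrical} if in such a region each $C_g$ is the product of the $h$-axis with a periodic chain on $\cE$. The cycle $Z$ is cylindrical: only the translates $\delta M$ with an endpoint at $\infty$ reach large height. We write $C_{\le T}$ for the truncation of a chain at height $T$.

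If $C=\mathsf cC$, then $C_g$ is oscillating in the variable $x$. Indeed,
\[
\delta(\beta,0)\,g=g\cdot k^{-1}\delta(\beta/a,0)k .
\]
For a suitable ideal $\Lambda'$ and $\beta\in\Lambda'/\fp_1\Lambda'$, the last factor lies in $\cK$ away from $\fp_1$, and runs through a unipotent radical modulo $\fp_1$. For the same reason, a form fixed by $\mathsf c$ is cuspidal.

\begin{lemma}\label{lem:W}
We have $Z=\partial W$ and $Z^B=\partial W^B$, where $W=\mathsf c\,\mathsf t\,W_1$ with $W_1$ cylindrical, and $W^B=\mathsf t\,W_1^B$.
\end{lemma}
\begin{proof}
Write $Z=\mathsf t^2Z_1$, where $Z_1$ is defined with the unit element at $\fp_2$. Since $Z_1=\mathsf cZ_1$, lemma \ref{lem:bound} applies to its cross-section at each cusp. So $Z_1$ is the sum of a compact cycle and the boundary of a cylindrical chain. The operator $\mathsf t$ turns the compact cycle into a boundary and preserves cylindrical chains. Hence $\mathsf tZ_1=\partial W_1$. The argument for $Z^B$ is the same, without cusps.
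\end{proof}

Call a form on $X$ \emph{axial} if it is invariant under $\CC^\times\times\R_{>0}^r$ and supported within bounded distance of $M$. Define axial forms on $\HH^3$ in the same way. With $U=K_+\cap\cK_A$, $\cK_\TT=\cK^B\cap\TT(\Af)$ and $U_\TT=\TT(K)\cap\cK_\TT$, put
\[
\langle\beta,C\rangle=\vol(\cK_A)\sum_{a\in\Af^\times/K_+\cK_A}\eta(a)\int_{C_a/U}\beta,\qquad
\langle\beta_0,C\rangle_B=\vol(\cK_\TT)\sum_{a\in\TT(\Af)/\TT(K)\cK_\TT}\int_{C_a/U_\TT}\beta_0
\]
for axial forms and compact chains. Equivalently, $\langle\beta,C\rangle=\int_C\beta^Y$, where $\beta^Y$ is the weighted, locally finite sum of the translates of $\beta$. For a cylindrical chain we take the limit over the truncations $C_{\le T}$.

We use three standard facts on cusp forms; see \cite[\S I.2]{MW} for the first two and \cite{Borel} for the third. Let $\Delta=\Delta_0+\cdots+\Delta_r$ be the Hodge Laplacian of $X$, split according to the factors.
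\begin{enumerate}
\item[(A)] A smooth cuspidal form $\omega$ on $Y$, all of whose derivatives are bounded by one power of the height, is rapidly decreasing with all its derivatives. Moreover $\sup(1+\Ht)|\omega|\ll\|(1+\Delta)^k\omega\|_{L^2}$ for some fixed $k$.
\item[(B)] The square-integrable cusp forms have an orthonormal basis of joint eigenforms of the nonnegative operators $\Delta_j$.
\item[(C)] The harmonic cusp forms inject into $\mathrm H^*(Y,\CC)$.
\end{enumerate}
For smooth axial $\beta$, fact (A) applies to $\mathsf c\beta^Y$. Truncation commutes with $\mathsf c$, and the mass of $W_{\le T}$ is $O(\log T)$. Hence
\begin{equation}\label{eq:pair}
\langle\beta,W\rangle=\int_W\mathsf c\beta^Y\quad\text{converges absolutely, and}\quad\langle d\beta,W\rangle=\langle\beta,Z\rangle,
\end{equation}
for $\beta$ of the appropriate degrees.

From now on $\theta=\theta_1\wedge\cdots\wedge\theta_r$, where $\theta_j$ is a compactly supported $1$-form in $t_j=x_j/y_j$ of integral $-1$.

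\begin{lemma}\label{lem:regular}
Let $\beta_0=k(|w|/h)\,d\arg w$, with $k$ continuous and compactly supported on $[0,\infty)$. Extend it by zero to $M_0$. Then
\[
\langle\beta_0\wedge\theta,Z\rangle=2^r\langle\beta_0,Z^B\rangle_B .
\]
\end{lemma}
\begin{proof}
Let $J(\xi)$ be the integral of $\beta_0$ over the geodesic from $\xi$ to $1$. The geodesic $\delta(b,c)M_0$ runs from $b$ to $1/c$, so by invariance its integral is $J(bc)$.

On the right, elements $\delta\in Hj$ have weight zero because of $S$, and $\delta\in\TT(K)$ contributes nothing. The group $\TT(K)^2$ acts freely on the remaining elements. At the complex place $1+zj=\delta(b,c)$ with $bc=\rho z\bar z$. Unfolding gives $\langle\beta_0,Z^B\rangle_B=\sum_\xi O(\xi)J(\xi)$.

On the left, matrices with a zero diagonal entry have weight zero, and so has the identity, since $\Phi_\pm(0)=0$. The function $\arg w$ is constant on $\delta(b,0)M$ and on $\delta(0,c)M$. There remain the elements $\delta(b,c)a$ with $\xi=bc\ne0,1$, on which $K_+\times K_+$ acts freely. The integral of $\theta_j$ over the geodesic from $b_j$ to $1/c_j$ is $\sgn b_j$ if $\xi_j<0$, and zero otherwise. So we may assume all $\xi_j<0$, and then $a\in K_+$. The double cosets with given $\xi$ correspond to the $2^r$ classes $b\in K^\times/K_+$. By lemma \ref{lem:match}(i), each contributes $\sgn(b)^2O(\xi)J(\xi)$.

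Both sums are finite, because the supports confine $(1-\xi)^{-1}\in K$ to a compact set of adeles.
\end{proof}

\subsection{The rotation angle and the cusps}
Put
\[
\kappa_0=\psi(|w|/h)\,d\arg w,\qquad\Theta_0=d\big(\psi(|w|/h)\big)\wedge d\arg w,\qquad\Theta=\Theta_0\wedge\theta .
\]
The forms $\Theta_0$ and $\Theta$ are smooth, closed and axial. Up to a factor $\pm2\pi$ they are Thom forms of $M_0$ and $M$.

The group $U_\TT$ is infinite cyclic. Its generator acts on $\HH^3$ by $(w,h)\mapsto(uw,|u|h)$. Here $u$, of the form $z/\bar z$, is a unit of $H$ of relative norm one, and we may assume $|u|>1$. Define
\[
\mathcal V=\vol(\cK_\TT)\cdot\#\big(\TT(\Af)/\TT(K)\cK_\TT\big)\cdot\log u\ \in\ \CC/2\pi i\Q .
\]

\begin{proposition}\label{prop:stokes}
Let $J=\langle\kappa_0,Z^B\rangle_B$, in the sense of lemma \ref{lem:regular}. Modulo $\pi\Q$,
\begin{align}
\langle\Theta_0,W^B\rangle_B&\equiv J+\mu\im\mathcal V,\label{eq:B}\\
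\langle\Theta,W\rangle&\equiv2^rJ-\im\big(\bI(\Phi_+)+(-1)^r\,\bI(\Phi_-)\big).\label{eq:G}
\end{align}
\end{proposition}
\begin{proof}
In the solid torus $\HH^3/U_\TT$, the cycle $Z^B_a$ contains the core with weight $\mu$. Only finitely many of its other geodesics meet the support of $\kappa_0$. Replace the core by a nearby parallel closed curve, over which $\kappa_0$ has integral $\arg u$ modulo $2\pi$. If another geodesic crosses the core, bend it slightly; this changes its integral by $\pm\pi$. These moves add to $W^B_a$ chains on which $\Theta_0$ vanishes. For a $2$-chain whose boundary misses the core, Stokes' formula for $\kappa_0$ holds up to $2\pi$ times its intersection number with the core, which is rational. This proves \eqref{eq:B}.

For \eqref{eq:G}, note that (a), (b) and \eqref{eq:stokes} hold equally for $\kappa_0\wedge\theta$ on $X/U=\R_{>0}\times\cE/U$. Apply \eqref{eq:stokes} to $(W_{\le T})_a/U$ for large $T$. Near $M$ the boundary of this chain consists of $(Z_{\le T})_a$ and of two cross-sections, at the cusps $\infty$ and $0$. The first part contributes $2^rJ$ in total, by lemma \ref{lem:regular}, after bending as above the finitely many $\delta M_0$ that cross $M_0$.

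Near $\infty$, the cycle $Z_a$ is the product of the upward $h$-axis with $Z_\varphi$, where $\varphi=\Phi_+(a^{-1}\cdot)$. So $W_a$ is \emph{minus} the product of this axis with an oscillating chain $W_\infty$ such that $\partial W_\infty=Z_\varphi$. The cross-section thus enters the boundary as $-W_\infty$. On $\{\Ht=T\}$ the form $\kappa_0\wedge\theta$ restricts to the form $\im\kappa_{T'}$ of section \ref{sec:reg}, with $T'=(T/|a|)^{1/2}$. The contribution therefore tends to $-\im I_U(\varphi)$.

Near $0$ we apply $\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)\in\Gamma$. It preserves $|w|/h$ and changes the signs of $d\arg w$ and of every $t_j$. So it turns $\kappa_0\wedge\theta$ into $(-1)^{r+1}$ times a form of the same kind. It sends $\delta(0,c)M$, which has weight $\Phi_-(ac)$, to $(-1)^{r+1}\delta(-c,0)M$. The two signs cancel, and by \eqref{eq:scale} the contribution tends to
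\[
-\im I_U(\Phi_-(-a\,\cdot))=-(-1)^r\im I_U(\Phi_-(a\,\cdot)).
\]
All these congruences hold modulo one discrete subgroup $\pi m^{-1}\Z$, independent of $T$, so they survive the limit. Summing over $a$ gives \eqref{eq:G}.
\end{proof}

\subsection{Comparison}

\begin{proposition}\label{prop:compare}
$\langle\Theta,W\rangle=2^r\langle\Theta_0,W^B\rangle_B$.
\end{proposition}
\begin{proof}
We spread out the two Thom forms. This does not change the difference of the two sides, and in the limit each side vanishes.

Fix an even Schwartz function $\chi$ with $\chi(0)=1$ and compactly supported Fourier transform. For $s>0$ put $R_j=\chi(s\sqrt{\Delta_j})$ and $R=R_0R_1\cdots R_r$. Write $\chi(s\lambda)=1+\lambda^2\chi_1(\lambda)$. Then $\chi_1$ is even, with continuous compactly supported Fourier transform. By finite propagation speed for the wave equation, $\chi_1(\sqrt{\Delta_j})$ acts on smooth forms on the $j$-th factor and enlarges supports by a bounded amount. It commutes with $d$ and with isometries. For a closed form $\omega$ on that factor,
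\[
R_j\omega=\omega+d\big(d^*\chi_1(\sqrt{\Delta_j})\,\omega\big).
\]

Thus $R_0\Theta_0=\Theta_0+d\beta_0$ with $\beta_0$ smooth and axial. Like $\Theta_0$, the form $\beta_0$ changes sign under the reflection $w\mapsto\bar w$. So $\beta_0=k(|w|/h)\,d\arg w$ for some $k$, and it vanishes along $M_0$. Similarly $R_j\theta_j-\theta_j$ is the differential of a compactly supported function of $t_j$. Hence $\tilde\theta=\bigwedge_jR_j\theta_j$ is another permitted choice of $\theta$, and $\tilde\theta=\theta+d\Xi$ with $\Xi$ compactly supported in $t$. We obtain
\[
R\Theta=\Theta+d\big(\beta_0\wedge\tilde\theta+\Theta_0\wedge\Xi\big).
\]
The form $\Theta_0\wedge\Xi$ vanishes on every $\delta M$, whose projection to $\HH^3$ is a curve. By \eqref{eq:pair} and lemma \ref{lem:regular},
\begin{equation}\label{eq:difference}
\langle R\Theta,W\rangle-\langle\Theta,W\rangle=2^r\big(\langle R_0\Theta_0,W^B\rangle_B-\langle\Theta_0,W^B\rangle_B\big).
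\end{equation}

Now let $s\to\infty$. The operator $R$ has an invariant smooth kernel of bounded support, so $\mathsf c(R\Theta)^Y=R\,\mathsf c\Theta^Y$. It multiplies a joint eigenform with eigenvalues $\lambda_j$ by $\prod_j\chi(s\sqrt{\lambda_j})$. This factor is bounded, and tends to zero unless the form is harmonic. By (B) and dominated convergence, $R\,\mathsf c\Theta^Y$ tends to a harmonic cusp form $\omega$ in each of the norms $\|(1+\Delta)^k\,\cdot\,\|_{L^2}$. By (A),
\[
\langle R\Theta,W\rangle\longrightarrow\int_W\omega=\int_{\mathsf cW_1}\mathsf t\,\omega .
\]
By (C) and the choice of $\mathsf t$, we have $\mathsf t\omega=0$. Ordinary Hodge theory on the closed manifold $Y^B$ shows in the same way that $\langle R_0\Theta_0,W^B\rangle_B\to0$. The proposition follows from \eqref{eq:difference}.
\end{proof}

\section{Algebraicity of the gamma products}\label{sec:main}

\subsection{A class number formula with arguments}
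For a totally complex quadratic extension $H/K$ with character $\eta$, embed $H$ in $\CC$ over $K$, and let $u\in\cO_H^\times$ have infinite order and relative norm one. Put
\[
\cL(\eta)=\frac{L'(0,\eta)}{\log|u|}\,\log u\ \in\ \CC/2\pi i\Q .
\]
The coefficient is a nonzero rational number, as the next proof recalls. Thus $\cL(\eta)$ does not depend on $u$ or on the embedding.

\begin{lemma}\label{lem:volume}
$\cL(\eta)=2^{r+\nu}\,\mathcal V$.
\end{lemma}
\begin{proof}
Since $\mathcal V$ is a rational multiple of $\log u$, it suffices to compare real parts. Now $\re\mathcal V$ is the volume of $\mathcal C=(\TT(\Af)\times\R)/\TT(K)$, where $z$ maps to $\log|z/\bar z|\in\R$.

For $F=K$ or $H$, let $\mathcal C_F$ be the group of norm one idele classes modulo the maximal compact subgroup at infinity. Give $\widehat\cO_F^\times$ volume one, and use at infinity the measure that defines the regulator. Then $\mathcal C_F$ has volume $h_FR_F/w_F$, and $\mathcal C=\mathcal C_H/\mathcal C_K$. The inclusion $K\subset H$ doubles the logarithmic coordinate at each of the $r$ real places. The image of $\widehat\cO_H^\times$ has index $2^\nu$ in the maximal compact subgroup of $\TT(\Af)$. Hence
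\[
2^{r+\nu}\re\mathcal V=\frac{h_HR_H/w_H}{h_KR_K/w_K}=L'(0,\eta),
\]
by the class number formula at $s=0$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $K\subset\CC$ have one complex place and at least one real place. Let $\ff\ne\cO_K$ be a nonzero ideal, and $\fa$ an ideal of prime norm $\ell$, prime to $\ff$. Let $\eta$ be a character of $\Cl^+(\ff)$ with $\eta^2=1$. If $\eta$ belongs to a totally complex quadratic extension of $K$, then
\[
\sum_{\fb\in\Cl^+(\ff)}\eta(\fb)\log\bG(\fb)\equiv\frac{\eta(\fa)-\ell}{2}\prod_{\fp\mid\ff}\big(1-\eta(\fp)\big)\cdot\cL(\eta)\pmod{2\pi i\Q},
\]
where $\eta(\fp)$ refers to the primitive character and is $0$ at ramified primes. For every other $\eta$ the sum lies in $2\pi i\Q$.
\end{theorem}
\begin{proof}
Take $\cK_A=\widehat\cO_K^\times\cap(1+\ff\widehat\cO_K)$ and $\Phi=\ell\,1_{1+\ff\widehat\cO_K}-1_{1+\ff\fa^{-1}\widehat\cO_K}$. The classes in $\Af^\times/K_+\cK_A$ are represented by ideles equal to $1$ at the primes dividing $\ff$ and generating the ideals $\fb^{-1}$. Theorem \ref{thm:rep} and the definition of $q$ give
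\[
\bI(\Phi)=\vol(\cK_A)\sum_\fb\eta(\fb)\log\bG(\fb),\qquad
q(\Phi)=\vol(\cK_A)\,\big(\ell-\eta(\fa)\big)\prod_{\fp\mid\ff}\big(1-\eta(\fp)\big).
\]
By lemma \ref{lem:unique}, it remains to show that $\im\bI_\eta=-\frac12\im\cL(\eta)$ in the totally complex case. Propositions \ref{prop:stokes} and \ref{prop:compare} give
\[
\im\big(\bI(\Phi_+)+(-1)^r\,\bI(\Phi_-)\big)\equiv-2^r\mu\im\mathcal V\pmod{\pi\Q}.
\]
By lemmas \ref{lem:unique} and \ref{lem:match}(ii), the left side is $2^{1-\nu}\mu\im\bI_\eta$. Divide by the nonzero rational number $\mu$ and apply lemma \ref{lem:volume}.
\end{proof}

\subsection{Units and the reciprocity law}

\begin{corollary}\label{cor:two}
Let $H'\subset\CC$ be an extension of $K$ of exponent two, contained in the narrow ray class field modulo $\ff$. For $g\in\mathrm{Gal}(H'/K)$ let $\bG(g)$ be the product of the $\bG(\fb)$ over the classes with Artin symbol $g$. Then there are an integer $m\ge1$ and a unit $\ve\in\cO_{H'}^\times$ such that
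\[
\bG(g)^m=g(\ve)\qquad\text{for all }g\in\mathrm{Gal}(H'/K).
\]
The unit $\ve$ has absolute value one at every place above a real place of $K$. In particular each $\bG(g)$ is an algebraic unit.
\end{corollary}
\begin{proof}
By Fourier inversion and theorem \ref{thm:main},
\[
\log\bG(g)\equiv\sum_\eta c_\eta\,\eta(g)\log u_\eta\pmod{2\pi i\Q},\qquad c_\eta\in\Q .
\]
Here $\eta$ runs over the characters of the totally complex quadratic subextensions, and $u_\eta$ is a unit of relative norm one in the corresponding field. We have $g(u_\eta)=u_\eta^{\eta(g)}$, and $u_\eta$ has absolute value one above the real places. Take $\ve=\prod_\eta u_\eta^{mc_\eta}$ with $m$ sufficiently divisible.
\end{proof}

Up to roots of unity, these are the three assertions of the conjecture of \cite{BCG}, for extensions of exponent two and base fields of any degree. By \eqref{eq:klf}, the numbers $\bG(g)$ have the absolute values prescribed for the smoothed Stark units. If $\Cl^+(\ff)$ itself has exponent two, every single $\bG(\fb)$ is an algebraic unit.

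Now let $H/K$ be any totally complex quadratic extension, and take for $\ff$ its conductor times an inert prime. The rational factor in theorem \ref{thm:main} is then nonzero. So $\ve$ is a nonzero power of $u$, and $H=K(\bG(1)^m)$.

\subsection{Complex lengths}

\begin{corollary}\label{cor:length}
Let $N$ be an orientable arithmetic hyperbolic $3$-manifold whose invariant trace field $K\subset\CC$ has degree $r+2\ge3$. Modulo $2\pi i\Q$, the complex length of every closed geodesic of $N$ is a rational multiple of $\sum_\fb\eta(\fb)\log\bG(\fb)$, for a suitable $\ff$ and a quadratic character $\eta$ of $\Cl^+(\ff)$.
\end{corollary}
\begin{proof}
The field $K$ has one complex place, and the invariant quaternion algebra of $N$ is ramified at all real places \cite[Chapter 8]{MR}. A power of the holonomy of the geodesic comes from an integral element of norm one in this algebra. That element generates a totally complex quadratic extension $H/K$, in which it is a unit $u$ of relative norm one. So the complex length is a rational multiple of $\log u$ modulo $2\pi i\Q$. Apply theorem \ref{thm:main} with $\ff$ chosen as above.
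\end{proof}

\end{document}
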